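\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\norm[1]{\lVert#1\rVert}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\dist{dist}

\begin{document}

\title[The optimal range for higher order equations]{The optimal range of $p$ in the Dirichlet problem for scalar higher order elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^p$ Dirichlet problem for a real constant coefficient elliptic equation of order $2m\geq4$ in a Lipschitz domain in $\R^{n+1}$, $n\geq3$, is well posed when $2\leq p\leq 2n/(n-2)$. The upper endpoint was known to be optimal for $n\leq 2m$. We prove that it is optimal for scalar equations of every order $2m\geq4$ in all remaining dimensions. The counterexamples are homogeneous solutions in smooth cones. They also show that the eigenvalue-free strip of Kozlov and Maz'ya cannot be widened in these dimensions.
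\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $m\geq2$ be an integer and let
\begin{equation}\label{eqn:L}
Lu=(-1)^m\sum_{\abs\alpha=\abs\beta=m}A_{\alpha\beta}\,\partial^{\alpha+\beta}u
\end{equation}
be a scalar elliptic operator with real constant coefficients. Let $\Omega\subset\R^{n+1}$ be a bounded Lipschitz domain with connected boundary. We study the Dirichlet problem
\begin{equation}\label{eqn:D}
\left\{\begin{aligned}
Lu&=0\text{ in }\Omega,\\
\partial^\gamma u&=\partial^\gamma F\text{ on }\partial\Omega\text{ for }\abs\gamma\leq m-1,\\
N(\nabla^{m-1}u)&\in L^p(\partial\Omega)
\end{aligned}\right.
\end{equation}
and the regularity problem
\begin{equation}\label{eqn:R}
\left\{\begin{aligned}
Lu&=0\text{ in }\Omega,\\
\partial^\gamma u&=\partial^\gamma F\text{ on }\partial\Omega\text{ for }\abs\gamma\leq m-1,\\
N(\nabla^{m}u)&\in L^p(\partial\Omega),
\end{aligned}\right.
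\end{equation}
where $N$ is the nontangential maximal operator and boundary values are nontangential limits almost everywhere.

Nontangential estimates for higher order equations are usually proved at $p=2$ by a Rellich identity and then extended to nearby exponents. This is so in the classical theory. It is also so in the work of Barton, Hofmann and Mayboroda \cite{BarHM} on rough $t$-independent coefficients, where the Neumann problem is solved in $L^2$ and layer potentials are bounded for $p$ near~$2$. There is no maximum principle to interpolate with, and a basic question is how far from $p=2$ such estimates persist.

We answer this question for the problem~\eqref{eqn:D} and the class~\eqref{eqn:L} in the dimensions where it was open (see Corollary~\ref{cor:range}). All of our examples use the operators
\begin{equation}\label{eqn:Leps}
L_\varepsilon=(-\Delta)^{m-2}\Bigl(\bigl(\partial_{x_n}^2-\partial_{x_1}^2-\dots-\partial_{x_{n-1}}^2\bigr)^2+\varepsilon^2\Delta^2\Bigr),\qquad\varepsilon>0.
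\end{equation}

\subsection{The $L^p$ Dirichlet problem}

We first recall what is known; the survey \cite{BarM16} has a fuller account. For the Laplacian, Dahlberg \cite{Dah79} solved the Dirichlet problem for $2\leq p<\infty$. The $L^2$ problem was solved for $\Delta^2$ by Dahlberg, Kenig and Verchota \cite{DahKV86}, for $\Delta^m$ by Verchota \cite{Ver90}, and for every operator~\eqref{eqn:L} by Pipher and Verchota \cite{PipV95B}. For $n\geq3$, Shen \cite{She06A,She06B} proved that the problem~\eqref{eqn:D} is well posed whenever
\begin{equation}\label{eqn:Shen}
2\leq p\leq\frac{2n}{n-2}.
\end{equation}
For each fixed $L$ and $\Omega$, well posedness extends slightly beyond both endpoints.

If $3\leq n\leq 2m$, the upper endpoint in~\eqref{eqn:Shen} is optimal. The examples come from the solutions in the exterior of a thin cone found by Maz'ya, Nazarov and Plamenevskii \cite{MazNP83}; see \cite{PipV92,PipV95A}. If $n>2m$, the same examples exclude only $p>2m/(m-1)$. For fourth order equations in high dimensions, this leaves almost the whole interval $(2,4]$ undecided.

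In these dimensions the model operators do better than~\eqref{eqn:Shen}. Shen reached the exponent $2m/(m-1)$ for $\Delta^m$ when $n=2m+1$, and for $\Delta^2$ when $n=6$ \cite{She06B}. He also improved on~\eqref{eqn:Shen} for $\Delta^2$ in every higher dimension \cite{She06C}. One might therefore expect a larger range for all scalar equations once $n>2m$. Our first main theorem shows that there is none.

\begin{thm}\label{thm:main}
Let $m\geq2$, $n\geq2m+1$ and $\delta>0$. For every sufficiently small $\varepsilon>0$ there is a bounded Lipschitz domain $\Omega\subset\R^{n+1}$ with connected boundary such that the following statements hold for $L=L_\varepsilon$.
\begin{enumerate}
\item[(i)] There is an $F\in C_0^\infty(\R^{n+1})$ for which the problem~\eqref{eqn:D} has no solution for any $p\geq\frac{2n}{n-2}+\delta$.
\item[(ii)] With $F=0$, the problem~\eqref{eqn:D} has a nonzero solution for $1<p\leq2-\delta$, and the problem~\eqref{eqn:R} has a nonzero solution for $1<p\leq\frac{2n}{n+2}-\delta$.
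\item[(iii)] There is an unbounded function $U\in\mathring W^2_m(\Omega)$ with $LU\in C^\infty(\overline\Omega)$ such that $\nabla^mU\notin L^p(\Omega)$ for all $p\geq\frac{2(n+1)}{n}+\delta$.
\end{enumerate}
\end{thm}

The exponent $2(n+1)/n$ in part~(iii) corresponds, by Sobolev embedding, to a gain of half a derivative over the energy estimate. See \cite{Gen25} for positive results on $W^p_m$ estimates in Lipschitz domains.

Parts (i) and (ii), together with the theorems of Pipher--Verchota and Shen, give the following characterization.

\begin{cor}\label{cor:range}
Let $m\geq2$, $n\geq2m+1$ and $1<p<\infty$. The problem~\eqref{eqn:D} is well posed for every scalar elliptic operator~\eqref{eqn:L} of order $2m$ and every bounded Lipschitz domain in $\R^{n+1}$ with connected boundary if and only if $2\leq p\leq2n/(n-2)$.
\end{cor}

In particular, $p=2$ is the only exponent that works for all real scalar fourth order equations in all dimensions. The operator in Theorem~\ref{thm:main} depends on~$\delta$. We do not determine the optimal range for an individual operator such as $\Delta^2$.

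\subsection{Homogeneous solutions in cones}

Let $\Gamma\subset\R^d$ be an open cone. Consider nonzero solutions to
\begin{equation}\label{eqn:cone}
\left\{\begin{aligned}
Lu&=0\text{ in }\Gamma,\\
\partial^\gamma u&=0\text{ on }\partial\Gamma\setminus\{0\}\text{ for }\abs\gamma\leq m-1,\\
u(rX)&=r^\lambda u(X)\text{ for }r>0.
\end{aligned}\right.
\end{equation}
The degrees $\lambda\in\mathbb{C}$ govern the behavior of solutions near a conical point. The function $u$ has finite energy near the vertex exactly when $\re\lambda>m-d/2$. Kozlov and Maz'ya proved that if $\Gamma$ lies above a Lipschitz graph and is smooth away from its vertex, then no degree lies in the strip
\begin{equation}\label{eqn:strip}
\abs{\re\lambda-m+d/2}\leq1/2.
\end{equation}
See \cite{KozM88} and \cite[Chapter~11]{KozMR01}. Thin cones show that this strip is optimal for $d\leq2m+1$.

In higher dimensions thin cones produce degrees close to~$0$, far from the edge of the strip. Maz'ya and Nazarov \cite{MazN86} observed that such a degree can be negative for $\Delta^2+a\partial_d^4$ when $d\geq8$, because the fundamental solution changes sign; see also \cite{Maz02}. Degrees close to $m-d/2$ are known for operators with discontinuous coefficients \cite{Maz68,Dav97}. For recent counterexamples concerning the polyharmonic operator, see \cite{Li26}.

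Our second main theorem shows that constant coefficient scalar equations attain the extreme behavior, both in general cones and in Lipschitz cones.

\begin{thm}\label{thm:cone}
Let $m\geq2$, $n\geq2m+1$ and $\delta>0$. If $\varepsilon>0$ is sufficiently small and $L=L_\varepsilon$, then the problem~\eqref{eqn:cone} has a nonzero solution $u\in C^\infty(\overline\Gamma\setminus\{0\})$ with
\begin{equation}\label{eqn:degree}
m-\frac n2<\re\lambda<m-\frac n2+\delta
\end{equation}
in each of the following:
\begin{enumerate}
\item[(a)] some connected open cone $\Gamma\subset\R^n$ that is smooth away from its vertex;
\item[(b)] some cone $\Gamma=\{(x,t)\in\R^{n+1}:t>\psi(x)\}$, where $\psi$ is homogeneous of degree $1$ and smooth in $\R^n\setminus\{0\}$.
\end{enumerate}
\end{thm}

By part~(a), no improvement of the energy bound holds for all operators and all cones. By part~(b), the strip~\eqref{eqn:strip} is optimal for every $d\geq2m+2$.

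The proof of Theorem~\ref{thm:cone} runs as follows. We first impose a single condition, $u=0$, on a circular double cone $\Sigma\subset\R^n$, and look for $u$ as a single layer potential with homogeneous density. By symmetry, the boundary condition reduces to one scalar equation for~$\lambda$.

As $\varepsilon\to0$, the reciprocal of the symbol of $L_\varepsilon$ concentrates on the light cone. We choose the aperture of $\Sigma$ so that the Fourier transform of the density of critical homogeneity vanishes there. Hurwitz's theorem then gives a degree near $m-n/2$.

Finally, we replace $\Sigma$ by many subcones of codimension $2m-1$. These are large enough to see the values of a function but too small to see its derivatives, so the full Dirichlet condition on them approximates the single condition on~$\Sigma$. This step uses a simple case of spectral synthesis \cite{Hed81}, and is in the spirit of the homogenization of perforated domains \cite{CioM82}.

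\subsection{Outline}

Section~\ref{sec:dfn} contains our notation. In Section~\ref{sec:prelim} we collect known results and prove that degrees of homogeneity are stable under monotone approximation. The single layer potential on $\Sigma$ is studied in Section~\ref{sec:S}. Theorems~\ref{thm:cone} and~\ref{thm:main} are proved in Section~\ref{sec:Dirichlet}.

\section{Definitions}\label{sec:dfn}

From now on $m\geq2$ and $n\geq2m+1$, and we put
\begin{equation*}\kappa=n/2-m\geq1/2.\end{equation*}
We work in $\R^d$ with $d=n$ or $d=n+1$, so that $d>2m$. Points of $\R^{n+1}$ are written $(x,t)\in\R^n\times\R$, and points of $\R^n$ are written $x=(y,s)\in\R^{n-1}\times\R$. Functions may be complex valued. Cones have their vertex at the origin.

\subsection{Elliptic differential operators}

We take $A_{\alpha\beta}=A_{\beta\alpha}$. Ellipticity means that the symbol $L(\xi)=\sum A_{\alpha\beta}\xi^{\alpha+\beta}$ is positive for $\xi\neq0$. We write
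\begin{equation*}
\langle\varphi,u\rangle_L=\sum_{\abs\alpha=\abs\beta=m}A_{\alpha\beta}\int\overline{\partial^\alpha\varphi}\,\partial^\beta u.
\end{equation*}
Formula~\eqref{eqn:Leps} defines an elliptic operator in $\R^n$ and another in $\R^{n+1}$, according to the meaning of~$\Delta$. The two agree on functions independent of~$t$, and we call both $L_\varepsilon$. The Fourier transform is $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$.

\subsection{Function spaces and boundary data}

We let $W^p_k$ be the Sobolev space of functions with derivatives of order at most $k$ in $L^p$, and $\mathring W^2_m(\Omega)$ the closure of $C_0^\infty(\Omega)$ in $W^2_m(\Omega)$.

Let $\HH$ be the completion of $C_0^\infty(\R^d)$ in the norm $\norm{\nabla^mu}_{L^2}$. By Plancherel's theorem, $\langle\,\cdot\,,\cdot\,\rangle_L$ is an equivalent inner product on~$\HH$. If $Z\subset\R^d$ is a linear subspace of codimension greater than $2(m-j)$, then Hardy's inequality gives
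\begin{equation}\label{eqn:Hardy}
\norm{\dist(\,\cdot\,,Z)^{j-m}\,\nabla^ju}_{L^2}\leq C\norm{\nabla^mu}_{L^2}.
\end{equation}
Taking $Z=\{0\}$, we see that $\HH\subset W^2_{m,loc}(\R^d)$ and that multiplication by a function in $C_0^\infty(\R^d)$ is bounded on~$\HH$. If $E\subset\R^d$ is closed, then $\HH_E$ denotes the closure of $C_0^\infty(\R^d\setminus E)$ in~$\HH$.

For a bounded Lipschitz domain $\Omega\subset\R^{n+1}$ and $Q\in\partial\Omega$, we set
\begin{equation*}Nf(Q)=\sup\{\abs{f(X)}:X\in\Omega,\ \abs{X-Q}<a\dist(X,\partial\Omega)\},\end{equation*}
where $a\geq2$ is a large fixed number. Each $X\in\Omega$ is admitted in this supremum for all $Q$ in a boundary ball of radius comparable to $\dist(X,\partial\Omega)$. Hence
\begin{equation}\label{eqn:pointwise}
\abs{f(X)}\leq C\dist(X,\partial\Omega)^{-n/p}\norm{Nf}_{L^p(\partial\Omega)}.
\end{equation}
We call the problem~\eqref{eqn:D} well posed if it has a unique solution for each $F\in C_0^\infty(\R^{n+1})$, with $\norm{N(\nabla^{m-1}u)}_{L^p(\partial\Omega)}\leq C\norm{\nabla^{m-1}F}_{L^p(\partial\Omega)}$.

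\subsection{Homogeneous solutions}

The next definition covers both the Dirichlet condition and the single condition $u=0$.

\begin{defn}
A closed subspace $V\subset\HH$ is \emph{admissible} if it is invariant under dilations and under multiplication by functions in $C_0^\infty(\R^d)$.

Let $B$ be $\R^d$ or a ball centered at~$0$. A function $u\in W^2_{m,loc}(B)$ is a \emph{$V$-solution} in $B$ if $\chi u\in V$ for all $\chi\in C_0^\infty(B)$, and $\langle\varphi,u\rangle_L=0$ for all $\varphi\in V$ with compact support in~$B$.

If $I\subset\R$ is an open interval, we say that $V$ \emph{has a degree over $I$} if there is a nonzero $V$-solution in $\R^d$ that is homogeneous of some degree $\lambda$ with $\re\lambda\in I$.
\end{defn}

If $E$ is a closed cone, then $\HH_E$ is admissible. In that case it is enough to check the equation for $\varphi\in C_0^\infty(B\setminus E)$.

\section{Preliminaries}\label{sec:prelim}

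In this section we recall the $L^2$ theory and some standard facts about smooth cones. We then prove the two lemmas needed to pass from one boundary condition to another.

\subsection{Known results}

\begin{thm}[\cite{PipV95B}]\label{thm:PV}
Let $L$ be an elliptic operator of the form~\eqref{eqn:L}, let $\Omega$ be a bounded Lipschitz domain with connected boundary, and let $F\in C_0^\infty(\R^{n+1})$. Then the problem~\eqref{eqn:D} with $p=2$ has exactly one solution~$u$, and this solution satisfies $N(\nabla^mu)\in L^2(\partial\Omega)$.
\end{thm}

The following facts are classical; see \cite[Chapter~10]{KozMR01}.

\begin{lem}\label{lem:smooth}
Let $\Gamma\subset\R^d$ be an open cone such that $\omega=\Gamma\cap S^{d-1}$ is a smooth domain, and let $E=\R^d\setminus\Gamma$. If $u$ is a nonzero $\HH_E$-solution that is homogeneous of degree~$\lambda$, then $u\in C^\infty(\overline\Gamma\setminus\{0\})$ and $u$ solves the problem~\eqref{eqn:cone}.

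Furthermore, whenever the problem~\eqref{eqn:cone} has a nonzero solution in $C^\infty(\overline\Gamma\setminus\{0\})$ of degree~$\lambda$, it also has one of degree $2m-d-\overline\lambda$.
\end{lem}

\begin{proof}
The first statement is elliptic regularity up to a smooth boundary. For the second, define $\mathfrak A(\lambda)$ by $L(r^\lambda f(\theta))=r^{\lambda-2m}\mathfrak A(\lambda)f(\theta)$. This operator on the sphere has positive principal symbol, so its Dirichlet problem in $\omega$ is Fredholm of index zero. Because $L$ is symmetric, the formal adjoint of $\mathfrak A(\lambda)$ is $\mathfrak A(2m-d-\overline\lambda)$. The two Dirichlet kernels therefore have the same dimension.
\end{proof}

\subsection{Cutting off near a subspace}

\begin{lem}\label{lem:cutoff}
Let $Z\subset\R^d$ be a proper linear subspace. There are functions $\chi_k\in C_0^\infty(\R^d\setminus Z)$ such that $\chi_ku\to u$ in $\HH$ in each of the following cases:
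\begin{enumerate}
\item[(a)] $Z$ has codimension greater than $2m$, and $u\in\HH$;
\item[(b)] $Z$ has codimension $2m-1$, and $u\in\HH$ has zero trace on~$Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho=\dist(\,\cdot\,,Z)$. Choose a smooth function $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $\chi_k(X)=\eta(\abs X/k)(1-\eta(k\rho(X)))$. Then $\abs{\nabla^i\chi_k}\leq C\rho^{-i}$, and so
\begin{equation*}\abs{\nabla^m(u-\chi_ku)}\leq C\sum_{j=0}^m\rho^{j-m}\abs{\nabla^ju}.\end{equation*}
The left side vanishes near any given point off $Z$ once $k$ is large. By dominated convergence, it suffices to show that the right side is in~$L^2$.

The bound~\eqref{eqn:Hardy} handles all terms in case~(a), and all terms with $j\geq1$ in case~(b). For the remaining term, note that on almost every $(2m-1)$-plane orthogonal to $Z$, the function $u$ is continuous and vanishes at the point of~$Z$. In polar coordinates on such a plane, the one-dimensional inequality $\int_0^\infty\abs{u}^2\rho^{-2}\,d\rho\leq4\int_0^\infty\abs{\partial_\rho u}^2\,d\rho$ gives
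\begin{equation*}\norm{\rho^{-m}u}_{L^2}\leq2\norm{\rho^{1-m}\nabla u}_{L^2}<\infty.\qedhere\end{equation*}
\end{proof}

\subsection{Stability of degrees}

\begin{lem}\label{lem:stable}
Let $V$ and $V_1,V_2,\dots$ be admissible. Suppose either that the spaces $V_j$ decrease and $\bigcap_jV_j=V$, or that they increase and $\bigcup_jV_j$ is a dense subspace of~$V$. If $V$ has a degree over an open interval~$I$, then so does $V_j$ for all large~$j$.
\end{lem}

\begin{proof}
Let $B$ be the unit ball, and fix a real $\chi\in C_0^\infty(B)$ with $\chi=1$ on $\frac12B$. Define $K:W^2_m(B)\to\HH$ by
\begin{equation*}
\langle\varphi,Kf\rangle_L=\langle\varphi,\chi f\rangle_L-\langle\chi\varphi,f\rangle_L\qquad\text{for all }\varphi\in\HH.
\end{equation*}
The terms with $m$ derivatives on both $\varphi$ and $f$ cancel, and the others have coefficients in $C_0^\infty(B)$. By Rellich's theorem, $K$ is compact.

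For an admissible space~$W$, let $\Pi_W$ be the projection onto $W$ that is orthogonal for $\langle\,\cdot\,,\cdot\,\rangle_L$. Define a compact operator $T_W$ on $W^2_m(B)$ by
\begin{equation*}T_Wf(X)=(\Pi_WKf)(X/2),\qquad X\in B.\end{equation*}
If $f\in W^2_m(B)$ is a $W$-solution in $B$, then $\chi f\in W$, and $\langle\chi\varphi,f\rangle_L=0$ for all $\varphi\in W$. Thus $\Pi_WKf=\chi f$, and so
\begin{equation}\label{eqn:T}
T_Wf(X)=f(X/2).
\end{equation}

In particular, if $V$ has a nonzero solution of degree~$\lambda$ with $\re\lambda\in I$, then $2^{-\lambda}$ is an eigenvalue of~$T_V$. Under either hypothesis $\Pi_{V_j}\to\Pi_V$ strongly. Since $K$ is compact, $T_{V_j}\to T_V$ in operator norm. A nonzero eigenvalue of a compact operator is isolated and persists under small perturbations \cite[Section~IV.3]{Kat95}. Hence, for large~$j$, the operator $T_{V_j}$ has an eigenvalue $\mu\neq0$ with $-\log_2\abs\mu\in I$.

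Fix such a~$j$, put $W=V_j$, and let $T_Wf=\mu f$ with $f\neq0$. The function $v=\Pi_WKf$ lies in $W$. If $\varphi\in W$ has compact support in $\frac12B$, then $\langle\varphi,v\rangle_L=\langle\varphi,Kf\rangle_L=0$. Thus $v$ is a $W$-solution in $\frac12B$, and $f=\mu^{-1}v(\,\cdot\,/2)$ is a $W$-solution in~$B$. By formula~\eqref{eqn:T}, $f(X/2)=\mu f(X)$ in~$B$. This relation extends $f$ to a $W$-solution in~$\R^d$.

Let $Y$ be the space of all $W$-solutions $u$ in $\R^d$ with $u(X/2)=\mu u(X)$. We have shown that $Y\neq\{0\}$. Restriction to $B$ embeds $Y$ in an eigenspace of $T_W$, so $Y$ is finite-dimensional. The dilations form a commutative group acting continuously on~$Y$, and so they have a common eigenvector. This eigenvector is homogeneous of some degree $\lambda'$ with $2^{-\lambda'}=\mu$. Thus $\re\lambda'\in I$.
\end{proof}

\section{The single layer potential on a circular cone}\label{sec:S}

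In this section $d=n$ and $L=L_\varepsilon$. For $c>0$, let
\begin{equation*}\Sigma=\{(y,s)\in\R^n:\abs s=c\abs y\},\end{equation*}
and let $V_\Sigma$ be the admissible space of functions in $\HH$ with zero trace on $\Sigma\setminus\{0\}$. No condition is placed on derivatives. We will choose $c$ in Section~\ref{sec:aperture}, reduce the boundary condition to a scalar equation in Section~\ref{sec:density}, and solve that equation in Section~\ref{sec:limit}.

\subsection{The aperture}\label{sec:aperture}

Define
\begin{equation*}J(\rho)=\int_{S^{n-2}}\theta_1\sin(\rho\theta_1)\,d\theta.\end{equation*}
This function is real analytic and not identically zero. It is a multiple of the Bessel function of order $(n-1)/2$ divided by $\rho^{(n-3)/2}$. Since $(n-2)/2=\kappa+m-1$, we have
\begin{equation}\label{eqn:J}
\abs{J(\rho)}\leq C\min(\rho,\rho^{-\kappa-m+1})\qquad\text{for }\rho>0.
\end{equation}
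Let
\begin{equation*}
\Phi(\zeta,\tau)=\int_0^\infty\rho^{\zeta-1}J(\rho)\cos(\tau\rho)\,d\rho,\qquad\abs{\re\zeta-\kappa}<1,\quad\tau\in\R.
\end{equation*}
By the bound~\eqref{eqn:J} and because $m\geq2$, the integral converges absolutely. The function $\Phi$ is holomorphic in~$\zeta$, and is even and continuous in~$\tau$. It is bounded uniformly in $\tau$ when $\zeta$ stays in a compact subset of the strip.

\begin{lem}\label{lem:aperture}
There is a $c>0$ such that $\Phi(\kappa,c)=0$.
\end{lem}

\begin{proof}
The function $k(\rho)=\abs\rho^{\kappa-1}J(\abs\rho)$ is even, continuous and integrable on~$\R$, and $k(0)=0$ because $\kappa>0$. Its Fourier transform is the real function $2\Phi(\kappa,\,\cdot\,)$. If this function did not change sign, monotone convergence would give
\begin{equation*}\int_\R\widehat k(\tau)\,d\tau=\lim_{h\to0^+}\int_\R\widehat k(\tau)\,e^{-h\tau^2}\,d\tau=2\pi k(0)=0.\end{equation*}
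Then $\widehat k$, and hence $k$, would vanish identically, which is false. So the even function $\Phi(\kappa,\,\cdot\,)$ changes sign, and therefore has a positive zero.
\end{proof}

We fix this value of $c$ for the rest of the paper.

\subsection{Homogeneous densities}\label{sec:density}

In the coordinates $\xi=\rho(\theta,\tau)$, with $\rho>0$, $\theta\in S^{n-2}$ and $\tau\in\R$, we have $d\xi=\rho^{n-1}\,d\rho\,d\theta\,d\tau$ and $L_\varepsilon(\xi)=\rho^{2m}\ell_\varepsilon(\tau)$, where
\begin{equation*}
\ell_\varepsilon(\tau)=(1+\tau^2)^{m-2}\bigl((\tau^2-1)^2+\varepsilon^2(1+\tau^2)^2\bigr).
\end{equation*}
Define a holomorphic function in the strip $\abs{\re z}<1$ by
\begin{equation}\label{eqn:g}
g_\varepsilon(z)=\int_\R\frac{\Phi(\kappa+z,c\tau)\,\Phi(\kappa-z,c\tau)}{\ell_\varepsilon(\tau)}\,d\tau.
\end{equation}

\begin{lem}\label{lem:density}
If $0<\re z<1/2$ and $g_\varepsilon(z)=0$, then there is a nonzero $V_\Sigma$-solution in $\R^n$ that is homogeneous of degree $z-\kappa$.
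\end{lem}

\begin{proof}
Let $\nu$ be the signed measure on $\Sigma$ given by
\begin{equation*}\int\varphi\,d\nu=\sum_\pm\int_{S^{n-2}}\varphi(\theta,\pm c)\,\theta_1\,d\theta.\end{equation*}
Its Fourier transform is
\begin{equation}\label{eqn:nu}
\widehat\nu(\rho\theta,\rho\tau)=-2i\,\theta_1J(\rho)\cos(c\tau\rho).
\end{equation}
Let $E^L$ be the fundamental solution of $L$ with Fourier transform $1/L(\xi)$. It is real, smooth away from~$0$, and homogeneous of degree $2m-n=-2\kappa$. Put $w=E^L*\nu$.

By~\eqref{eqn:J} and~\eqref{eqn:nu}, $\int\abs{\widehat\nu}^2/L\,d\xi<\infty$. Hence $w\in\HH$, and
\begin{equation}\label{eqn:w}
\langle\varphi,w\rangle_L=\int\overline\varphi\,d\nu\qquad\text{for all }\varphi\in\HH.
\end{equation}
The measure $\nu$ is carried by two spheres of dimension $n-2>n-2m$. So $w$ is continuous, and $\abs{w(x)}\leq C(1+\abs x)^{-2\kappa}$. Also, $w$ is smooth in the unit ball. Because $E^L$ is radial in $y$ and even in~$s$, the function $w$ is $y_1$ times a function of $\abs y$ and~$\abs s$.

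Let $w_r(x)=w(x/r)$, and define
\begin{equation}\label{eqn:u}
u(x)=\int_0^\infty r^{z-\kappa}\,w_r(x)\,\frac{dr}{r}.
\end{equation}
Since $0<\re z<\kappa$, the integral converges locally uniformly for $x\neq0$. It also converges in $W^2_m(B(0,R))$ for every~$R$. Indeed, for $r\leq2R$ we use $\norm{w_r}_\HH=r^\kappa\norm w_\HH$, while for $r>2R$ the functions $w_r$ are bounded in $W^2_m(B(0,R))$. Thus $u\in W^2_{m,loc}(\R^n)$, $u$ is continuous away from~$0$, and $u$ is homogeneous of degree $z-\kappa$.

We next check the equation. If $\varphi\in C_0^\infty(\R^n\setminus\{0\})$, then formula~\eqref{eqn:w} and a change of scale give
\begin{equation}\label{eqn:Lu}
\langle\varphi,u\rangle_L=\sum_\pm\int_0^\infty\!\!\int_{S^{n-2}}\overline{\varphi(r\theta,\pm cr)}\,\theta_1\,r^{\kappa+z-1}\,d\theta\,dr.
\end{equation}
In particular, $u\neq0$. By the trace theorem, formula~\eqref{eqn:Lu} remains valid for all $\varphi\in\HH$ with compact support in $\R^n\setminus\{0\}$. Applying Lemma~\ref{lem:cutoff}(a) with $Z=\{0\}$, we conclude that $\langle\varphi,u\rangle_L=0$ for every compactly supported $\varphi\in V_\Sigma$.

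It remains to show that $u=0$ on $\Sigma\setminus\{0\}$. By symmetry and homogeneity, there is a number $b$ such that $u(r\theta,\pm cr)=b\,r^{z-\kappa}\theta_1$. So it suffices to prove that $\int u\,d\nu=0$.

We have $\widehat{w_r}(\xi)=r^{2\kappa}\widehat\nu(r\xi)/L(\xi)$. By~\eqref{eqn:w}, Plancherel's theorem and~\eqref{eqn:nu},
\begin{align*}
\int w_r\,d\nu&=\frac{r^{2\kappa}}{(2\pi)^n}\int_{\R^n}\frac{\overline{\widehat\nu(r\xi)}\,\widehat\nu(\xi)}{L(\xi)}\,d\xi\\
&=c_n\,r^{2\kappa}\int_\R\int_0^\infty\rho^{2\kappa}J(r\rho)\cos(c\tau r\rho)\,J(\rho)\cos(c\tau\rho)\,\frac{d\rho}{\rho}\,\frac{d\tau}{\ell_\varepsilon(\tau)}
\end{align*}
for a constant $c_n>0$. Multiply by $r^{z-\kappa}$, integrate against $dr/r$, and substitute $\rho'=r\rho$. The power $r^{\kappa+z}\rho^{2\kappa}$ becomes $(\rho')^{\kappa+z}\rho^{\kappa-z}$. The triple integral converges absolutely, by~\eqref{eqn:J} and the integrability of $1/\ell_\varepsilon$. Therefore
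\begin{equation*}\int u\,d\nu=c_n\,g_\varepsilon(z)=0.\qedhere\end{equation*}
\end{proof}

\subsection{The limit $\varepsilon\to0$}\label{sec:limit}

\begin{lem}\label{lem:Sigma}
Let $0<\delta<1/2$. For all sufficiently small $\varepsilon>0$, the space $V_\Sigma$ has a degree over $(-\kappa,-\kappa+\delta)$.
\end{lem}

\begin{proof}
Outside any fixed neighborhood of $\{\pm1\}$, we have $\varepsilon/\ell_\varepsilon(\tau)\leq C\varepsilon(1+\tau^2)^{-m}$. Near $\pm1$,
\begin{equation*}\ell_\varepsilon(\tau)=2^m\bigl((\tau\mp1)^2+\varepsilon^2\bigr)\bigl(1+O(\abs{\tau\mp1})\bigr),\end{equation*}
uniformly in~$\varepsilon$. Thus the measures $\varepsilon\,d\tau/\ell_\varepsilon(\tau)$ have bounded mass and, when tested against bounded continuous functions, converge to point masses $2^{-m}\pi$ at $\pm1$. By formula~\eqref{eqn:g} and Vitali's theorem,
\begin{equation*}
\varepsilon\,g_\varepsilon(z)\to g_0(z)=2^{1-m}\pi\,\Phi(\kappa+z,c)\,\Phi(\kappa-z,c)
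\end{equation*}
locally uniformly in the strip $\abs{\re z}<1$.

By Lemma~\ref{lem:aperture}, $g_0(0)=0$. On the other hand, $\Phi(\,\cdot\,,c)$ is the Mellin transform of the nonzero function $J(\rho)\cos(c\rho)$, so $g_0$ is not identically zero. By Hurwitz's theorem, $g_\varepsilon$ has a zero $z$ with $\abs z<\delta$ for all small~$\varepsilon$.

If $\mu\in\R$, then
\begin{equation*}g_\varepsilon(i\mu)=\int_\R\frac{\abs{\Phi(\kappa+i\mu,c\tau)}^2}{\ell_\varepsilon(\tau)}\,d\tau>0,\end{equation*}
because $\Phi(\kappa+i\mu,\,\cdot\,)$ is the cosine transform of a nonzero integrable function. Hence $\re z\neq0$. Since $g_\varepsilon$ is even, we may assume $\re z>0$. Now apply Lemma~\ref{lem:density}.
\end{proof}

\section{The Dirichlet problem}\label{sec:Dirichlet}

In this section we prove the main theorems. We pass from $V_\Sigma$ to the Dirichlet condition in Section~\ref{sec:subcones}, to Lipschitz cones in Section~\ref{sec:Lipschitz}, and to nontangential estimates in Section~\ref{sec:final}.

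It is enough to prove Theorem~\ref{thm:cone} for $0<\delta<1/2$. In Sections~\ref{sec:subcones} and~\ref{sec:Lipschitz} we fix such a $\delta$, put $I=(-\kappa,-\kappa+\delta)$, and let $L=L_\varepsilon$ with $\varepsilon$ as in Lemma~\ref{lem:Sigma}.

\subsection{Subcones of codimension $2m-1$}\label{sec:subcones}

Write $y=(y',y'')\in\R^{n-2m+1}\times\R^{2m-2}$. For $b\in\R^{2m-2}$ with $\abs b<1$, let
\begin{equation*}\Sigma_b=\{(y,s)\in\Sigma:y''=\abs y\,b\}.\end{equation*}
These closed cones meet one another only at the origin. Each meets $S^{n-1}$ in a compact smooth submanifold of codimension $2m-1$. Let $b_1,b_2,\dots$ be distinct and dense in the open unit ball of $\R^{2m-2}$, and set $E_j=\Sigma_{b_1}\cup\dots\cup\Sigma_{b_j}$.

\begin{lem}\label{lem:subcones}
The spaces $\HH_{E_j}$ decrease, and $\bigcap_j\HH_{E_j}=V_\Sigma$.
\end{lem}

\begin{proof}
The first statement is clear. On the open set where $y'\neq0$ and $s\neq0$, use the smooth coordinates
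\begin{equation*}
\sigma=\Bigl(\abs y,\frac{y'}{\abs{y'}},\operatorname{sgn}s\Bigr),\qquad b=\frac{y''}{\abs y},\qquad h=\frac{\abs s}{\abs y}-c.
\end{equation*}
This set contains each $\Sigma_b\setminus\{0\}$, and it contains almost every point of~$\Sigma$. In these coordinates $\Sigma$ is given by $h=0$.

The pair $(b,h)$ ranges over an open subset of $\R^{2m-1}$, and $m>(2m-1)/2$. By the Sobolev embedding theorem, each $u\in\HH$ is a continuous function of $(b,h)$ with values in $L^2_{loc}(d\sigma)$, and these values depend continuously on~$u$. Consequently, the following are equivalent:
\begin{itemize}
\item $u\in V_\Sigma$;
\item $u$ has zero trace on $\Sigma_b\setminus\{0\}$ for every~$b$;
\item $u$ has zero trace on $\Sigma_{b_i}\setminus\{0\}$ for every~$i$.
\end{itemize}
Every $u\in\bigcap_j\HH_{E_j}$ has the third property, and so lies in~$V_\Sigma$.

Conversely, let $u\in V_\Sigma$ and fix~$j$. By Lemma~\ref{lem:cutoff}(a), we may assume that $u$ has compact support in $\R^n\setminus\{0\}$. After a partition of unity, we may assume that its support either misses $E_j$, or lies in a small coordinate patch that meets only one of the cones $\Sigma_{b_1},\dots,\Sigma_{b_j}$. In the second case that cone is flat in the coordinates above, it has codimension $2m-1$, and $u$ has zero trace on it. By Lemma~\ref{lem:cutoff}(b), $u$ is a limit in $W^2_m$ of functions with compact support disjoint from~$E_j$. In either case, mollifying shows that $u\in\HH_{E_j}$.
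\end{proof}

By Lemmas~\ref{lem:Sigma}, \ref{lem:subcones} and~\ref{lem:stable}, there is a $j$ such that $\HH_{E_j}$ has a degree over~$I$. We fix it and write $E=E_j$.

\begin{proof}[Proof of Theorem~\ref{thm:cone}(a)]
Let $E^k$ be the cone over the closed $1/k$-neighborhood of $E\cap S^{n-1}$ in $S^{n-1}$. The set $E\cap S^{n-1}$ is a compact smooth submanifold of codimension at least~$3$. So for large $k$, the complement of $E^k$ is connected and smooth away from its vertex.

The closed sets $E^k$ decrease to $E$, and so each compact subset of $\R^n\setminus E$ misses $E^k$ for large~$k$. Thus the spaces $\HH_{E^k}$ increase, and their union is dense in~$\HH_E$. Lemmas~\ref{lem:stable} and~\ref{lem:smooth} complete the proof.
\end{proof}

\subsection{Lipschitz cones}\label{sec:Lipschitz}

We now work in $\R^{n+1}$.

\begin{proof}[Proof of Theorem~\ref{thm:cone}(b)]
Let $u$ be a nonzero homogeneous $\HH_E$-solution in $\R^n$ with $\re\lambda\in I$, and put $\widetilde u(x,t)=u(x)$. Then $\widetilde u$ is homogeneous of degree~$\lambda$, and $L\widetilde u=0$ off $E\times\R$.

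On each ball in $\R^n$, the function $u$ is a $W^2_m$-limit of functions $\varphi_i\in C_0^\infty(\R^n\setminus E)$. If $\chi\in C_0^\infty(\R^{n+1})$, it follows that $\chi\widetilde u$ is a limit of functions $\chi(x,t)\varphi_i(x)$, and so $\chi\widetilde u\in\HH_{E\times\R}$. Thus $\HH_{E\times\R}$ has a degree over~$I$.

Next we truncate $E\times\R$ from above. For $M\in\mathbb N$, consider the closed cones
\begin{equation*}G_M=\{(x,t):x\in E,\ t\leq M\abs x\}.\end{equation*}
The spaces $\HH_{G_M}$ decrease and contain $\HH_{E\times\R}$. We claim that their intersection is $\HH_{E\times\R}$.

Let $v$ lie in the intersection. The axis $Z=\{x=0\}$ has codimension $n>2m$, so $\chi_kv\to v$ with $\chi_k$ as in Lemma~\ref{lem:cutoff}(a). For fixed $k$ and large~$M$, the sets $G_M$ and $E\times\R$ agree on the support of~$\chi_k$. Since $v\in\HH_{G_M}$, we get $\chi_kv\in\HH_{E\times\R}$. This proves the claim. By Lemma~\ref{lem:stable}, we may fix $M$ such that $\HH_{G_M}$ has a degree over~$I$.

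Finally, choose a smooth function $\varrho\geq0$ on $S^{n-1}$ whose zero set is $E\cap S^{n-1}$. Define
\begin{equation*}
\psi_k(x)=\abs x\bigl(M-k\,\varrho(x/\abs x)\bigr),\qquad\psi_k(0)=0.
\end{equation*}
The closed cones $P_k=\{(x,t):t\leq\psi_k(x)\}$ decrease, and their intersection is~$G_M$. As in part~(a), the spaces $\HH_{P_k}$ increase and have dense union in $\HH_{G_M}$. By Lemma~\ref{lem:stable}, some $\HH_{P_k}$ has a degree over~$I$. Take $\psi=\psi_k$ and apply Lemma~\ref{lem:smooth}.
\end{proof}

\subsection{Nontangential estimates}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$, $\psi$, $u$ and $\lambda$ be given by Theorem~\ref{thm:cone}(b), with $\delta$ replaced by a small number $\delta_0\in(0,1/2)$ that depends only on $n$ and~$\delta$. Write
\begin{equation*}\re\lambda=m-n/2+\tau,\qquad0<\tau<\delta_0.\end{equation*}
By Lemma~\ref{lem:smooth}, the problem~\eqref{eqn:cone} also has a nonzero solution $v$ whose degree has real part $m-n/2-1-\tau$. Both $u$ and $v$ are smooth in $\overline\Gamma\setminus\{0\}$. Thus, for $0\leq k\leq m$,
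\begin{equation}\label{eqn:size}
\abs{\nabla^ku(X)}\leq C\abs X^{m-k-n/2+\tau},\qquad\abs{\nabla^kv(X)}\leq C\abs X^{m-k-n/2-1-\tau}.
\end{equation}
Their degrees have negative real part, so neither function is a polynomial. By homogeneity, each bound in~\eqref{eqn:size} is therefore reversed, with another constant, in some open subcone of~$\Gamma$.

Let
\begin{equation*}\Omega=\{(x,t):\abs x<1,\ \psi(x)<t<R\},\qquad R=1+\max_{\abs x\leq1}\abs{\psi(x)}.\end{equation*}
This is a bounded Lipschitz domain with connected boundary, and it agrees with $\Gamma$ in the unit ball. If $\abs{X-Q}<a\dist(X,\partial\Omega)$, then $\abs Q\leq(a+1)\abs X$, because $0\in\partial\Omega$. All exponents in~\eqref{eqn:size} are negative, so the same bounds hold for $N(\nabla^ku)(Q)$ and $N(\nabla^kv)(Q)$, with $\abs Q$ in place of~$\abs X$.

Fix $\chi\in C_0^\infty(B(0,1))$ with $\chi=1$ near~$0$.

\emph{Part (i).} Choose $F\in C_0^\infty(\R^{n+1})$ equal to $(1-\chi)u$ on $\overline\Omega$. The derivatives of $\chi u$ of order at most $m-1$ vanish on $\partial\Omega\setminus\{0\}$. Also, $N(\nabla^{m-1}u)(Q)\leq C\abs Q^{1-n/2+\tau}$, and this function lies in $L^2(\partial\Omega)$. So $u$ solves the problem~\eqref{eqn:D} with data $F$ and $p=2$.

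Suppose that this problem has a solution for some $p\geq2n/(n-2)+\delta$. That solution is also an $L^2$ solution, so it equals $u$ by Theorem~\ref{thm:PV}. Now apply the bound~\eqref{eqn:pointwise} along a ray in $\Gamma$ on which $\nabla^{m-1}u\neq0$. We obtain
\begin{equation*}r^{1-n/2+\tau}\leq Cr^{-n/p}\qquad\text{for all small }r>0,\end{equation*}
and so $n/2-1-\tau\leq n/p$. This is false if $\delta_0$ is small enough.

\emph{Part (ii).} Extend $(1-\chi)v$ from $\overline\Omega$ to a function in $C_0^\infty(\R^{n+1})$, and let $v_0$ be the solution with this data given by Theorem~\ref{thm:PV}. Then $L(v-v_0)=0$ in $\Omega$, and the derivatives of $v-v_0$ of order at most $m-1$ have nontangential limit zero almost everywhere.

By~\eqref{eqn:pointwise}, $\abs{\nabla^{m-1}v_0(X)}\leq C\dist(X,\partial\Omega)^{-n/2}$. In contrast, $\abs{\nabla^{m-1}v}$ grows like $\abs X^{-n/2-\tau}$ along some ray in~$\Gamma$. Hence $v-v_0\neq0$. By~\eqref{eqn:size} and Theorem~\ref{thm:PV},
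\begin{align*}
N(\nabla^{m-1}(v-v_0))&\in L^p(\partial\Omega)&&\text{if }p<\frac{2n}{n+2\tau},\\
N(\nabla^{m}(v-v_0))&\in L^p(\partial\Omega)&&\text{if }p<\frac{2n}{n+2+2\tau}.
\end{align*}
For small $\delta_0$ these ranges contain the ones in the theorem.

\emph{Part (iii).} Let $U=\chi u$. By construction $u$ is an $\HH_{P_k}$-solution, so $U\in\mathring W^2_m(\Omega)$. The function $LU$ vanishes near the origin and is smooth in~$\overline\Omega$. Since $\re\lambda<0$, the function $U$ is unbounded. In an open subcone, $\abs{\nabla^mU(X)}$ is comparable to $\abs X^{-n/2+\tau}$ for small~$X$. Thus $\nabla^mU\notin L^p(\Omega)$ whenever $p\geq2(n+1)/(n-2\tau)$. For small $\delta_0$ this includes all $p\geq2(n+1)/n+\delta$.
\end{proof}

\begin{thebibliography}{DKV86}

\bibitem[BHM18]{BarHM} A. Barton, S. Hofmann and S. Mayboroda, \emph{Nontangential estimates on layer potentials and the Neumann problem for higher order elliptic equations}, arXiv preprint, August 2018.

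\bibitem[BM15]{BarM16} A. Barton and S. Mayboroda, \emph{Higher-order elliptic equations in non-smooth domains: history and recent results}, arXiv:1508.04993.

\bibitem[CM82]{CioM82} D. Cioranescu and F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, Vol.~II, Pitman, 1982.

\bibitem[Dah79]{Dah79} B. E. J. Dahlberg, \emph{On the Poisson integral for Lipschitz and $C^1$-domains}, Studia Math. \textbf{66} (1979).

\bibitem[DKV86]{DahKV86} B. E. J. Dahlberg, C. E. Kenig and G. C. Verchota, \emph{The Dirichlet problem for the biharmonic equation in a Lipschitz domain}, Ann. Inst. Fourier \textbf{36} (1986).

\bibitem[Dav97]{Dav97} E. B. Davies, \emph{Limits on $L^p$ regularity of self-adjoint elliptic operators}, J. Differential Equations \textbf{135} (1997).

\bibitem[Gen25]{Gen25} J. Geng, \emph{Higher order elliptic equations on nonsmooth domains}, arXiv:2502.09339.

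\bibitem[Hed81]{Hed81} L. I. Hedberg, \emph{Spectral synthesis in Sobolev spaces, and uniqueness of solutions of the Dirichlet problem}, Acta Math. \textbf{147} (1981).

\bibitem[Kat95]{Kat95} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1995.

\bibitem[KM88]{KozM88} V. A. Kozlov and V. G. Maz'ya, \emph{Spectral properties of the operator bundles generated by elliptic boundary value problems in a cone}, Funct. Anal. Appl. \textbf{22} (1988).

\bibitem[KMR01]{KozMR01} V. A. Kozlov, V. G. Maz'ya and J. Rossmann, \emph{Spectral problems associated with corner singularities of solutions to elliptic equations}, Amer. Math. Soc., 2001.

\bibitem[Li26]{Li26} H. Li, \emph{Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity}, arXiv:2611.39554.

\bibitem[Maz68]{Maz68} V. G. Maz'ya, \emph{Examples of nonregular solutions of quasilinear elliptic equations with analytic coefficients}, Funct. Anal. Appl. \textbf{2} (1968).

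\bibitem[Maz02]{Maz02} V. G. Maz'ya, \emph{The Wiener test for higher order elliptic equations}, Proceedings of the ICM, Beijing, 2002; arXiv:math/0304395.

\bibitem[MN86]{MazN86} V. G. Maz'ya and S. A. Nazarov, \emph{The vertex of a cone can be nonregular in the Wiener sense for a fourth-order elliptic equation}, Mat. Zametki \textbf{39} (1986).

\bibitem[MNP83]{MazNP83} V. G. Maz'ya, S. A. Nazarov and B. A. Plamenevskii, \emph{Singularities of solutions of the Dirichlet problem in the exterior of a thin cone}, Mat. Sb. \textbf{122} (1983).

\bibitem[PV92]{PipV92} J. Pipher and G. C. Verchota, \emph{The Dirichlet problem in $L^p$ for the biharmonic equation on Lipschitz domains}, Amer. J. Math. \textbf{114} (1992).

\bibitem[PV95a]{PipV95A} J. Pipher and G. C. Verchota, \emph{Maximum principles for the polyharmonic equation on Lipschitz domains}, Potential Anal. \textbf{4} (1995).

\bibitem[PV95b]{PipV95B} J. Pipher and G. C. Verchota, \emph{Dilation invariant estimates and the boundary G\r{a}rding inequality for higher order elliptic operators}, Ann. of Math. \textbf{142} (1995).

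\bibitem[She06a]{She06A} Z. Shen, \emph{The $L^p$ Dirichlet problem for elliptic systems on Lipschitz domains}, Math. Res. Lett. \textbf{13} (2006).

\bibitem[She06b]{She06B} Z. Shen, \emph{Necessary and sufficient conditions for the solvability of the $L^p$ Dirichlet problem on Lipschitz domains}, Math. Ann. \textbf{336} (2006).

\bibitem[She06c]{She06C} Z. Shen, \emph{On estimates of biharmonic functions on Lipschitz and convex domains}, J. Geom. Anal. \textbf{16} (2006); arXiv:math/0510053.

\bibitem[Ver90]{Ver90} G. C. Verchota, \emph{The Dirichlet problem for the polyharmonic equation in Lipschitz domains}, Indiana Univ. Math. J. \textbf{39} (1990).

\end{thebibliography}

\end{document}
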